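\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\dbb}{\bar\partial_b}
\newcommand{\Hone}{(\mathrm{H}_1)}
\newcommand{\Htwo}{(\mathrm{H}_2)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\title[The Poincar\'e lemma on real hypersurfaces]{A characterization of the Poincar\'e lemma for $\bar\partial_b$ on real hypersurfaces and local solvability in $\mathbb{C}^3$}
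\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition, in terms of polynomial hulls, for the tangential Cauchy--Riemann complex of a smooth real hypersurface of $\C^{n+1}$ to be locally exact in all the degrees $1,\dots,n-1$. Nothing is assumed about the Levi form. For $n=2$ this decides on which hypersurfaces of $\C^3$ the inhomogeneous CR system is locally solvable. We also find the first degree in which exactness fails at a minimal point of a pseudoconvex real-analytic hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

In 1972 A. Andreotti and C. D. Hill proved in \cite{AH} the Poincar\'e lemma for $\dbb$ on a real hypersurface $M\subset\C^{n+1}$, under conditions on the signature of the Levi form. With the negative results of A. Andreotti, G. Fredricks and M. Nacinovich \cite{AFN} this settles the nondegenerate case: for signature $(k,n-k)$ the lemma holds in degree $q\geq1$ exactly when $q\neq k,n-k$. Explicit solutions in the strictly pseudoconvex case are due to G. M. Henkin \cite{He}. For a degenerate Levi form the picture has remained incomplete. M.-C. Shaw \cite{Sh} proved local existence theorems near pseudoconvex points of finite type (see also \cite{MS}), and necessary conditions were found in \cite{CT} and \cite{HN}. Finding a condition that is both necessary and sufficient is a basic problem of the theory of locally integrable structures \cite{Tbook}. For real-analytic structures with a single first integral the answer is given by the homology of the fibers \cite{T83,ChT}. For hypersurfaces we know of no such answer, even for the first overdetermined case, the system $\mathrm{L}_1u=f_1$, $\mathrm{L}_2u=f_2$ on a hypersurface of $\C^3$.

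Our main theorem solves this case, and in every dimension it characterizes the smooth hypersurfaces on which the Poincar\'e lemma holds in all the intermediate degrees $1,\dots,n-1$. There are two conditions, both on the polynomial hull of a small piece of $M$. The first says that this hull never contains a full neighborhood of a point of $M$. The second says that it is not met by complex curves of a fixed size that avoid $M$, nor by more general sets satisfying the maximum principle. If $M$ contains no complex hypersurface, the two conditions mean that $M$ is pseudoconvex and contains no set of this kind. If $M$ is moreover real-analytic, they mean that $M$ is pseudoconvex and of finite type, so in that class Shaw's hypotheses are necessary. Our second theorem separates the degrees. Let $M$ be pseudoconvex and real-analytic, and let $d<n$ be the largest dimension of a complex variety in $M$ through $p$. Then the Poincar\'e lemma holds at $p$ in the degrees $1\leq q<n-d$ and fails in degree $n-d$.

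We take one device from the work of N. Braun Rodrigues \cite{BR} on propagation of Gevrey singularities, which builds on the theorem of N. Hanges and F. Treves \cite{HT}. It is the mechanism of his FBI estimates: the exponential of a solution commutes with the complex, and it makes the error due to a cutoff function exponentially small. In place of the Gaussian of the FBI transform we use exponentials and powers of holomorphic functions adapted to $M$. His work also treats propagation along the leaves of a foliation, in the form ``a leaf is either contained in the regular set or disjoint from it''. We prove such a statement for the points of $M$ interior to a hull, and it is the main step in the necessity of the first condition. Our existence proofs also owe something to the vanishing theorems of A. Martineau and M. Kashiwara for cohomology with supports in differences of Stein compact sets and in convex sets (see \cite{KKK}).

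Section \ref{sec:prelim} collects what we need on hulls and on the $\db$ equation. The characterization is proved in section \ref{sec:main} and made explicit for minimal hypersurfaces in section \ref{sec:minimal}. Section \ref{sec:degree} contains the second theorem, and the last section gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{The tangential Cauchy--Riemann complex}

Let $n\geq2$, $N=n+1$, and let $M\subset\C^N$ be a smooth embedded real hypersurface. A $q$-form will always mean a $(0,q)$-form.

\begin{defn}
The Poincar\'e lemma holds at $p\in M$ in degree $q\geq 1$ if every open neighborhood $V$ of $p$ in $M$ contains another one, $V'$, such that every smooth $\dbb$-closed $q$-form on $V$ equals $\dbb u$ on $V'$ for some smooth $u$.
\end{defn}

\noindent In this situation a sequence of closed forms tending to $0$ in $\mathcal{C}^\infty(V)$ has primitives tending to $0$ in $\mathcal{C}^\infty(V')$. This is the open mapping theorem, applied to the projection $(f,u)\mapsto f$ of the Fr\'echet space of pairs with $\dbb f=0$ on $V$ and $\dbb u=f$ on $V'$.

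Near $p$ we use affine coordinates $Z=(z,w)\in\C^n\times\C$ in which $p=0$ and $M=\{r=0\}$, where
\[
r=\Im w-\varphi(z,\Re w),\qquad \varphi(0)=0,\quad \mathrm{d}\varphi(0)=0.
\]
We write $D^\pm=\{\pm r>0\}$ and $\nu=(0,i)$, so that $r(Z+\epsilon\nu)=r(Z)+\epsilon$. The open ball of radius $\rho$ about $0$ is $B_\rho$, and $K_\rho=M\cap\overline{B_\rho}$. All radii are so small that $|\mathrm{d}\varphi|\leq 1/10$ on $B_{10\rho}$. The polynomial hull of a compact set $K$ is $\widehat K$. We shall use three classical facts (see \cite{BER}).

\begin{itemize}
\item (Baouendi--Treves) Every neighborhood $V$ of $p$ in $M$ contains some $K_\rho$ on which all smooth CR functions on $V$ are uniform limits of polynomials.
\item (Lewy) If the Levi form at $p$ is not zero, then each $\widehat{K_\rho}$ contains one side of $M$ near $p$. It contains the side $D^\mp$ if $D^\pm$ is not Levi pseudoconvex at $p$.
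\item (Tr\'epreau, Tumanov) If $M$ is minimal at $p$, that is, if it contains no complex hypersurface through $p$, then each $\widehat{K_\rho}$ contains one side of $M$ near $p$.
\end{itemize}

The projection $Z\mapsto z$ maps the complex tangent spaces $\mathrm{T}^c_xM$ isomorphically onto $\C^n$. Hence a segment in $\C^n$ lifts, from a given initial point, to a unique curve in $M$ tangent to $\mathrm{T}^cM$, and $|\mathrm{d}w|\leq|\mathrm{d}z|/10$ along it. Suppose that the segments issuing from one point fill a convex domain of a complex affine subspace, and that the Levi form vanishes along their lifts. Then, as in the proof of the Frobenius theorem, the lifts sweep out the graph of a holomorphic function.

\subsection{Local maximum sets}

The following notion is studied in \cite{Sl}.

\begin{defn}
A locally closed set $X\subset\C^N$ is a local maximum set if no smooth strictly plurisubharmonic function, defined near a point $x\in X$, has a local maximum on $X$ at $x$.
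\end{defn}

\noindent Translates, relatively open subsets and locally closed unions of such sets are again of this kind. Let $X$ be a local maximum set closed in an open set $U$, and let $B\Subset U$ be a ball. If $\psi$ is smooth near $X\cap\overline B$ and its complex Hessian is nonnegative at the points of $X\cap B$, then
\begin{equation}\label{eq:max}
\psi(a)\leq\max_{X\cap\partial B}\psi,\qquad a\in X\cap B,
\end{equation}
as one sees by adding $\epsilon|Z|^2$ to $\psi$. If a locally closed set $X$ is not a local maximum set, Taylor's formula gives $x\in X$, $c>0$ and a holomorphic polynomial $h$ with
\begin{equation}\label{eq:peak}
h(x)=0,\qquad \Re h\leq-c|Z-x|^2\quad\text{on $X$ near $x$}.
\end{equation}

\begin{lem}\label{lem:examples}
The following are local maximum sets:
\begin{enumerate}
\item a complex variety without isolated points;
\item $\widehat L\setminus L$, for $L$ compact;
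\item the complement of a pseudoconvex open set $\Omega$;
\item an open subset of $M$ on which the Levi form is nowhere definite.
\end{enumerate}
\end{lem}

\begin{proof}
We must exclude \eqref{eq:peak}. In (1) it contradicts the maximum principle, and in (2) Rossi's local maximum modulus principle \cite{St}. In (3) we may suppose $h\not\equiv0$, since otherwise $x$ is isolated and any linear $h$ will do. For a small ball $B$ about $x$, the varieties $\{h=\epsilon\}\cap\overline B$, $\epsilon>0$, lie in $\Omega$. As $\epsilon\to0$ they accumulate at $x$, while their boundaries stay in a compact subset of $\Omega$. This contradicts pseudoconvexity. In (4) we would have $\mathrm{d}\Re h=a\,\mathrm{d}r$ at $x$ for some $a\in\mathbb{R}$, and the Hessian of $\Re h-ar$ would be negative definite on $\mathrm{T}_xM$. The Levi form would then be definite at $x$.
\end{proof}

\subsection{The $\db$ equation on star-shaped hulls}

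For a bounded open set $S$ let $\widehat S$ be the union of the hulls of its compact subsets. Translating these subsets we see that $\widehat S$ is open, and that each compact subset of $\widehat S$ lies in one such hull. So $\widehat S$ is a polynomially convex open set, and in particular it is pseudoconvex. If $S$ is star-shaped with respect to every point of a ball, so is $\widehat S$, because homotheties preserve hulls. In that case we call $\Omega=\widehat S$ a \emph{star-shaped hull}. It has Lipschitz boundary. Therefore a smooth form supported in $\overline\Omega$ is flat on $\C^N\setminus\Omega$, and a smooth form on $\Omega$ whose derivatives are all bounded extends smoothly to $\C^N$.

\begin{prop}\label{prop:dbar}
Let $\Omega$ be a star-shaped hull and $1\leq j\leq N$.
\begin{enumerate}
\item Every $\db$-closed $j$-form smooth on $\overline\Omega$ has a primitive smooth on $\overline\Omega$.
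\item Let $g$ be a smooth $\db$-closed $j$-form on $\C^N$ supported in $\overline\Omega$. If $j=N$, assume that $\int Pg\wedge\mathrm{d}Z=0$ for all polynomials $P$. Then $g$ has a smooth primitive supported in $\overline\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
A theorem of A. Dufresnoy \cite{Du} gives exactness, in positive degrees, for Whitney forms on a compact set $K$ that has pseudoconvex neighborhoods $\Omega_\epsilon$ with
\[
\{\operatorname{dist}(\cdot,K)<c\epsilon\}\subset\Omega_\epsilon\subset\{\operatorname{dist}(\cdot,K)<C\epsilon\}
\]
for all small $\epsilon$. The dilates of $\Omega$ about the center of the ball are such neighborhoods of $\overline\Omega$. This proves (1).

J. Brinkschulte \cite{Br} proved that, for a bounded pseudoconvex Lipschitz domain, the complex of smooth forms supported in $\overline\Omega$ is exact in the degrees $1,\dots,N-1$ and has closed range in degree $N$. By the Hahn--Banach theorem it remains to show that, when $j=N$, the form $g$ is annihilated by every distribution $H$ on $\C^N$ that is holomorphic in $\Omega$. Contracting $g$ towards the center we approximate it in $\mathcal{C}^\infty_c(\C^N)$ by forms with compact support in $\Omega$, still orthogonal to the polynomials. By the Oka--Weil theorem $H$ annihilates these forms.
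\end{proof}

Let $\beta^\pm$ be the ball of radius $\rho/8$ about $\pm\rho\nu/2$. The bound on $\mathrm{d}\varphi$ gives
\begin{equation}\label{eq:star}
\pm r\big(tc+(1-t)Z\big)\geq\pm(1-t)r(Z)+t\rho/8,\qquad c\in\overline{\beta^\pm},\ Z\in\overline{B_\rho},\ 0\leq t\leq1.
\end{equation}
So $\Omega^\pm_\rho=\widehat{D^\pm\cap B_\rho}$ are star-shaped hulls, contained in $B_\rho$. If $L\subset D^\pm\cap B_\rho$ is compact, then $\widehat L\cap D^\mp$ is an open subset of $\widehat L\setminus L$ whose boundary in $\widehat L$ lies in $K_\rho$. Rossi's principle therefore yields
\begin{equation}\label{eq:rossi}
\Omega^\pm_\rho\cap D^\mp\subset\widehat{K_\rho}.
\end{equation}

\section{A characterization of the Poincar\'e lemma by polynomial hulls}\label{sec:main}

We consider the following conditions at a point $p\in M$.

\begin{itemize}
\item[$\Hone$] There is a compact neighborhood $K$ of $p$ in $M$ such that no point of $M$ is an interior point of $\widehat K$.
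\item[$\Htwo$] For every open neighborhood $U$ of $p$ in $\C^N$ there is a compact neighborhood $K$ of $p$ in $M$ such that $\widehat K\cap X=\emptyset$ for every local maximum set $X$ that is closed in $U$ and disjoint from $M$.
\end{itemize}

\noindent We begin with the second condition. The proof combines a current in the style of \cite{DS} with the Koszul argument of \cite{La}.

\begin{prop}\label{prop:H2}
If the Poincar\'e lemma holds at $p$ in the degrees $1,\dots,n-1$, then $\Htwo$ holds at $p$.
\end{prop}

\begin{proof}
Fix a ball $B\Subset U$ about $p$. Let $X$ be as in $\Htwo$ and let $a\in X\cap B$. For real $\psi\in\mathcal{C}^\infty_c(B)$ let $A$ be the supremum on $X$ of the norm of its complex Hessian. Applying \eqref{eq:max} to $\pm\psi+A|Z|^2$ we get $|\psi(a)|\leq CA$. By the Hahn--Banach theorem there are measures $T_{jk}$ on $X\cap\overline B$ with
\begin{equation}\label{eq:delta}
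\delta_a=\sum_{j,k}\partial_{Z_j}\partial_{\overline{Z_k}}T_{jk}\qquad\text{in }B.
\end{equation}

Let $e_1,\dots,e_N$ generate an exterior algebra and anticommute with the $\mathrm{d}\overline{Z_j}$. Let $\iota$ be the antiderivation with $\iota e_j=Z_j-a_j$, so that $\iota^2=0$ and $\iota\db=-\db\iota$. Set
\[
\sigma=\sum_j\frac{\overline{Z_j-a_j}}{|Z-a|^2}\,e_j,\qquad \omega_k=\sigma\wedge(\db\sigma)^k,\quad 0\leq k\leq n.
\]
Away from $a$ we have $\iota\omega_0=1$ and $\iota\omega_{k+1}=\db\omega_k$. The form $\omega_n$ is a constant multiple of the Bochner--Martinelli kernel, so the current $\db\omega_n$ is a multiple of $\delta_a$. By \eqref{eq:delta} there is a current $S$ in $B$, supported in $X$, such that $\omega_n-S$ is closed, hence exact, in $B$. Thus $\omega_n$ is exact in $B\setminus X$ as a current. By the Dolbeault isomorphism it has a smooth primitive $\alpha_{n-1}$ there.

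Now restrict to $M\cap B$, which does not meet $X$. The form $\omega_{n-1}+\iota\alpha_{n-1}$ is $\dbb$-closed. If $k\geq1$ and $\dbb\alpha_{k-1}=\omega_k+\iota\alpha_k$, then $\omega_{k-1}+\iota\alpha_{k-1}$ is again closed. Using the Poincar\'e lemma in the degrees $n-1,\dots,1$, we arrive at $\omega_0+\iota\alpha_0=\sum b_je_j$. The $b_j$ are smooth CR functions on a neighborhood $V$ of $p$ that does not depend on $X$ or $a$, and
\[
\sum_j(Z_j-a_j)b_j=1.
\]
Choose $K=K_\rho\subset V\cap B$ by the Baouendi--Treves theorem, and approximate the $b_j$ on $K$ by polynomials $P_j$. The polynomial $1-\sum(Z_j-a_j)P_j$ is small on $K$ and equals $1$ at $a$. So $a\notin\widehat K$. Since $\widehat K\subset B$, this proves $\Htwo$.
\end{proof}

For $\Hone$ we need a propagation result. As in \cite{BR} we use the foliation near the leaf. Here, however, we must reach the boundary of the foliated set, where the leaf may end, so the theorem of \cite{HT} does not apply directly. We deform a disc, as in Tumanov's approach to propagation \cite{Tu}.

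\begin{lem}\label{lem:propagation}
Suppose that $T=M\cap\Int\widehat{K_\rho}$ is Levi flat. Then an integral curve, in $M\cap B_\rho$, of a smooth section of $\mathrm{T}^cM$ is either contained in $T$ or disjoint from $T$.
\end{lem}

\begin{proof}
Suppose not. By Bony's theorem \cite{Bo}, a closed set is invariant under a vector field that is orthogonal to all its exterior normals. So there are $y\in(M\cap B_\rho)\setminus T$ and a smooth function $\tau$ on $M$ near $y$ such that $\tau(y)=0$, $\{\tau>0\}\subset T$, and $\mathrm{d}\tau(y)$ does not vanish on $\mathrm{T}^c_yM$.

Lift from $y$ the rays of a complex line $z=z(y)+\sigma\xi$, $\sigma\in\C$, where $\xi$ is chosen so that $\tau=\Re\sigma+O(|\sigma|^2)$ on the lifts. For small $\delta$ we have $\tau>0$ over $\{|\sigma-\delta|\leq\delta\}\setminus\{0\}$. Putting $\sigma=\delta(1-\zeta)$ we obtain a smooth map $A:\overline\Delta\to M\cap B_\rho$, holomorphic in the unit disc $\Delta$, with
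\[
A(1)=y,\qquad A(\overline\Delta\setminus\{1\})\subset T.
\]
Next lift the radii of this disc from the point of $M$ obtained from $A(0)$ by adding $t$ to $\Re w$. The last component $w(\zeta,t)$ of the lift is smooth. For each $R<1$ it is holomorphic in $|\zeta|<R$ when $t$ is small, because $T$ is open and Levi flat. Hence $e=\partial_tw(\cdot,0)$ is smooth on $\overline\Delta$ and holomorphic in $\Delta$. The vector $(0,e)$ is tangent to $M$, and $\Re e>0$, since $\Re e$ solves a linear differential equation along each radius with initial value $1$. It follows that
\[
\mathrm{d}r_{A(\zeta)}\big(0,e(\zeta)\eta\big)=c(\zeta)\Im\eta,\qquad \eta\in\C,
\]
with $c>0$ on $\overline\Delta$.

Set $g(\zeta)=-i\big[(1-\zeta)+(1-\zeta)^2\big]$ and $A_\epsilon=A+\epsilon(0,eg)$. Then $A_\epsilon(1)=y$ and
\[
r(A_\epsilon(\zeta))=\epsilon c(\zeta)\Im g(\zeta)+O(\epsilon^2|1-\zeta|^2).
\]
We have $\Im g(e^{i\theta})=|1-e^{i\theta}|^2(\cos\theta-1/2)$, and $\Im g(t)\leq-(1-t)$ for $0\leq t\leq1$. Let $I$ be the arc $|\theta|\leq\pi/4$. Fix $\epsilon>0$ so small that $A_\epsilon$ maps $\overline\Delta$ into $B_\rho$ and $\overline{\partial\Delta\setminus I}$ into $\Int\widehat{K_\rho}$, and that for some $c_1>0$
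\[
r(A_\epsilon(\zeta))\geq c_1|1-\zeta|^2\quad(\zeta\in I),\qquad r(A_\epsilon(t))\leq-c_1(1-t)\quad(0\leq t\leq1).
\]
Consider the translated disc $A'=A_\epsilon+y-A_\epsilon(t)$, for which $A'(t)=y$. By Taylor's formula,
\[
r(A'(\zeta))\geq c_1|1-\zeta|^2+c_1(1-t)-C(1-t)|1-\zeta|-C(1-t)^2,\qquad\zeta\in I.
\]
This is positive if $t<1$ is close to $1$. For such $t$ the disc $A'$ lies in $B_\rho$, and its boundary lies in the open set $D^+\cup\Int\widehat{K_\rho}$.

The small translates $A''$ of $A'$ have the same properties and cover a neighborhood of $y$. Each $A''$ maps the boundary of $\{\zeta\in\Delta:r(A''(\zeta))<0\}$ into $\widehat{K_\rho}$, and hence maps this whole set into $\widehat{K_\rho}$. So $\widehat{K_\rho}$ contains the points of $D^-$ near $y$. Replacing $g$ by $-g$ we get the same for $D^+$. Thus $y\in T$, a contradiction.
\end{proof}

We are now ready for the characterization.

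\begin{thm}\label{thm:main}
Let $M\subset\C^{n+1}$, $n\geq2$, be a smooth real hypersurface. The following are equivalent:
\begin{enumerate}
\item The Poincar\'e lemma holds at every point of $M$ in the degrees $1,\dots,n-1$.
\item Conditions $\Hone$ and $\Htwo$ hold at every point of $M$.
\end{enumerate}
In particular, on a hypersurface of $\C^3$ the equation $\dbb u=f$ is everywhere locally solvable for closed $(0,1)$-forms $f$ if and only if \textup{(2)} holds.
\end{thm}

\begin{proof}
$\textit{1}.\Rightarrow\textit{2}.$\,: Condition $\Htwo$ holds everywhere by Proposition \ref{prop:H2}. We first deduce that an open subset of $M$ on which the Levi form is nowhere definite is Levi flat. Let $x$ belong to such a set, and use coordinates centered at $x$. If $U$ is a small ball about $x$, Lemma \ref{lem:examples} shows that $(M+\epsilon\nu)\cap U$ is a local maximum set for all small $\epsilon\neq0$. It is closed in $U$ and disjoint from $M$. If the Levi form at $x$ were not zero, the hull of every neighborhood of $x$ would contain points $x+\epsilon\nu$ with $\epsilon\neq0$ arbitrarily small, against $\Htwo$.

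Now fix $p$. Let $V'\subset V$ be given by the Poincar\'e lemma in degree one, and let $K_\rho\subset V'$ be given by the Baouendi--Treves theorem for $V'$. Set $T=M\cap\Int\widehat{K_\rho}$. Suppose that the Levi form is definite at some $x\in T$. Then there is $h$ satisfying \eqref{eq:peak} on $M$. Let $\chi\in\mathcal{C}^\infty_c(V)$ be equal to $1$ near $x$ and supported where \eqref{eq:peak} holds. The closed forms
\[
\dbb(\chi e^{\lambda h})=e^{\lambda h}\,\dbb\chi,\qquad\lambda=1,2,\dots,
\]
tend to $0$ exponentially in $\mathcal{C}^\infty(V)$, so they have primitives $u_\lambda\to0$ on $V'$. The CR functions $g_\lambda=\chi e^{\lambda h}-u_\lambda$ are uniformly bounded on $K_\rho$, and they are limits of polynomials there. They therefore extend to uniformly bounded holomorphic functions on a fixed ball about $x$ contained in $\widehat{K_\rho}$, and are equicontinuous at $x$. But $g_\lambda(x)\to1$, while $g_\lambda\to0$ at every other point of $K_\rho$. This contradiction shows that the Levi form is nowhere definite on $T$. So $T$ is Levi flat.

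We claim that $\Hone$ holds with $K=K_{\rho/8}$. Suppose that $x\in M$ is interior to $\widehat K$, so that $x\in T\cap B_{\rho/8}$. Lift from $x$ the segments joining $z(x)$ to the points of $\{|z|<\rho/2\}$. The lifts stay in $B_\rho$, and by Lemma \ref{lem:propagation} they stay in $T$. They sweep out a holomorphic graph $w=\psi(z)$, $|z|<\rho/2$, contained in $M$ and passing through $x$. The function $w-\psi(z)$ is a uniform limit of polynomials on $\overline{B_{\rho/8}}$. It maps $K$ into
\[
\{\eta\in\C:|\Im\eta|\leq|\Re\eta|,\ |\eta|\leq\rho\}.
\]
This set has connected complement, so $w-\psi(z)$ maps $\widehat K$ into it as well. Hence $x+\epsilon\nu\notin\widehat K$ for $\epsilon\neq0$, a contradiction.

\medskip
$\textit{2}.\Rightarrow\textit{1}.$\,: Let $V$ be a neighborhood of $p$ in $M$. Choose $\rho$ such that $M\cap B_{2\rho}\subset V$ and no point of $M$ is interior to $\widehat{K_\rho}$. By \eqref{eq:rossi},
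\begin{equation}\label{eq:oneside}
M\cap\Omega^+_\rho\cap\Omega^-_\rho=\emptyset.
\end{equation}
Let $S$ be the union of the segments joining $\beta^+$ to $(D^+\cap B_\rho)\setminus\overline{B_{\rho/2}}$. This set is open and star-shaped with respect to $\beta^+$. By \eqref{eq:star} it lies in $D^+\cap B_\rho$ and misses some ball $B_\delta$, $\delta<\rho/2$. So $\widehat S\subset\Omega^+_\rho$ is a star-shaped hull. Apply $\Htwo$ with $U=B_{\delta/2}$, and take $\rho'<\delta/2$ with $K_{\rho'}\subset K$. We claim that
\begin{equation}\label{eq:disjoint}
\Omega^-_{\rho'}\cap D^+\cap\widehat S=\emptyset.
\end{equation}

Suppose that $a$ lies in this intersection, with $a\in\widehat L$ and $L\subset S$ compact. Set
\[
X=\big(B_\delta\setminus\Omega^-_\rho\big)\cup\big(B_\delta\cap\widehat L\cap D^+\big)\subset\overline{D^+}.
\]
Since $\widehat L\subset\Omega^+_\rho$, \eqref{eq:oneside} shows that $B_\delta\cap\widehat L\cap M$ lies in the first of the two sets. So $X$ is closed in $B_\delta$, and it is a local maximum set by Lemma \ref{lem:examples}. For small $\epsilon>0$ the set $(X+\epsilon\nu)\cap U$ is closed in $U$ and disjoint from $M$. It contains $a+\epsilon\nu$, which belongs to $\Omega^-_{\rho'}\cap D^+\subset\widehat{K_{\rho'}}$. This contradicts $\Htwo$ and proves \eqref{eq:disjoint}.

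Now let $f$ be a smooth closed $q$-form on $V$, with $1\leq q\leq n-1$. It has a smooth extension $\tilde f$ to $B_{2\rho}$ such that $\db\tilde f$ is flat on $M$ (see \cite{AH}). The form $1_{D^-}\db\tilde f$ is smooth and closed, so it equals $\db F^+$ with $F^+$ smooth in $B_{2\rho}$. With $F^-=\tilde f-F^+$ we have $f=(F^++F^-)|_M$, and $F^\pm$ is closed in $D^\pm$. By symmetry it suffices to find a primitive of $F^-$ on $M\cap B_{\rho'}$.

The form $g=\db F^-$ is supported in $\overline{D^+}$. Let $\chi\in\mathcal{C}^\infty_c(B_\rho)$ be equal to $1$ near $\overline{B_{\rho/2}}$. The form $\db(\chi g)$ has degree $q+2\leq N$ and is supported in $\overline S$. If $q+2=N$, it is orthogonal to the polynomials by Stokes' theorem. Applying Proposition \ref{prop:dbar}(2) first to $\widehat S$, and then to $\Omega^+_\rho$ in degree $q+1\leq N-1$, we find smooth forms $\gamma$ and $\alpha$ with
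\[
\db\gamma=\db(\chi g),\quad\supp\gamma\subset\overline{\widehat S},\qquad
\db\alpha=\chi g-\gamma,\quad\supp\alpha\subset\overline{\Omega^+_\rho}.
\]
By \eqref{eq:oneside}, $\alpha$ is flat on $M\cap\Omega^-_{\rho'}$. Hence
\[
F=F^--1_{D^+}\alpha
\]
is smooth on $\Omega^-_{\rho'}$, and all its derivatives are bounded. It is closed in $\Omega^-_{\rho'}\cap D^-$. In $\Omega^-_{\rho'}\cap D^+$ we have $\db F=\gamma$, which vanishes there by \eqref{eq:disjoint}. So Proposition \ref{prop:dbar}(1) gives $u$, smooth on $\overline{\Omega^-_{\rho'}}$, with $\db u=F$. Since $F=F^-$ on $D^-\cap B_{\rho'}$, the restriction of $u$ to $M\cap B_{\rho'}$ is the required primitive.
\end{proof}

\begin{rmk}\label{rmk:point}
The proof shows that $\Hone$ and $\Htwo$ at a single point $p$ give the Poincar\'e lemma at $p$. Only the necessity of $\Hone$ uses the Poincar\'e lemma at the neighboring points.
\end{rmk}

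\section{Minimal hypersurfaces}\label{sec:minimal}

On a minimal hypersurface the two conditions take a simpler form. We need a lemma whose idea goes back to N. Sibony \cite{Si}.

\begin{lem}\label{lem:psc}
Suppose that $D^+$ is pseudoconvex near $p$, and let $\rho$ be small.
\begin{enumerate}
\item If $X\subset\overline{D^+}\cap B_{3\rho}$ is a local maximum set, so is $X\cap M$.
\item The set $\overline{D^+}\cap\overline{B_\rho}$ is polynomially convex.
\item If $L\subset\overline{D^+}\cap\overline{B_\rho}$ is compact, then $(\widehat L\setminus L)\cap M$ is a local maximum set.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{DF1} there is a continuous function $\tau$ on $\overline{D^+}$ near $p$ that vanishes on $M$ and is negative and plurisubharmonic in $D^+$. Translating by $\epsilon\nu$ and mollifying, we approximate $\tau$ uniformly by smooth plurisubharmonic functions defined near $\overline{D^+}\cap\overline{B_{4\rho}}$. If \eqref{eq:peak} held on $X\cap M$, then for a small ball $B$ about $x$ and large $A$ the function $\Re h+A\tau$ would be negative on $X\cap\partial B$ and zero at $x$. This contradicts \eqref{eq:max} and proves (1).

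Let $L=\overline{D^+}\cap\overline{B_\rho}$, and suppose that $\min_{\widehat L}r=-s<0$. By (1), the intersection of $(\widehat L\setminus L)+s\nu$ with $M$ is a local maximum set. It is also compact and nonempty, which is impossible because $|Z|^2$ attains a maximum on it. This proves (2), and (3) follows from (1), (2) and Lemma \ref{lem:examples}.
\end{proof}

A real-analytic hypersurface is of finite D'Angelo type at $p$ if and only if it contains no complex curve through $p$ (see \cite{DA}). If a pseudoconvex hypersurface is of finite type at $p$, then by \cite{Ca} there is a neighborhood $K$ of $p$ in $M$ with the following property: for every $A$ there is a smooth function $\psi$ with $|\psi|\leq1$ and complex Hessian at least $A$ on $K$. Applying \eqref{eq:max} to $\psi-A|Z|^2$, with $A$ large, we obtain:

\begin{lem}\label{lem:finite}
If a pseudoconvex real-analytic hypersurface contains no complex curve through $p$, then it contains no local maximum set through $p$.
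\end{lem}

\begin{cor}\label{cor:minimal}
Let $M\subset\C^{n+1}$, $n\geq2$, be a smooth hypersurface that is minimal at every point. The following are equivalent:
\begin{enumerate}
\item The Poincar\'e lemma holds at every point in the degrees $1,\dots,n-1$.
\item Near each point one side of $M$ is pseudoconvex, and $M$ contains no nonempty local maximum set.
\end{enumerate}
If $M$ is real-analytic, \textup{(2)} means that $M$ is locally pseudoconvex and of finite D'Angelo type.
\end{cor}

\begin{proof}
Assume (1), and let $K$ be as in $\Hone$. By minimality $\widehat K$ contains one side of $M$ near $p$, say $D^+$. If $D^+$ were not Levi pseudoconvex at a point $x$ near $p$, then $\widehat K$ would also contain $D^-$ near $x$, against $\Hone$. If $X\subset M$ were a local maximum set through $p$, the translates $X+\epsilon\nu$ would contradict $\Htwo$, again by minimality.

Assume (2), with $D^+$ pseudoconvex. By Lemma \ref{lem:psc}(2), $\widehat{K_\rho}\subset\overline{D^+}$, which gives $\Hone$. Given $U$, take a small $\delta$ with $\overline{B_\delta}\subset U$ and let $L=\overline{D^+}\cap\partial B_\delta$. By Lemma \ref{lem:psc}(3), $p\notin\widehat L$, so $\widehat L$ misses $\overline{B_{\rho'}}$ for some $\rho'<\delta$. If $X$ is as in $\Htwo$, then $X\cap D^+$ is a local maximum set closed in $U$, and \eqref{eq:max} gives $X\cap D^+\cap B_\delta\subset\widehat L$. So $X$ misses $\widehat{K_{\rho'}}$, and Theorem \ref{thm:main} applies. The last assertion follows from Lemmas \ref{lem:examples}(1) and \ref{lem:finite}.
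\end{proof}

\section{The first degree of nonsolvability on pseudoconvex analytic hypersurfaces}\label{sec:degree}

For a real-analytic set $S$ through $p$, let $d(S)$ be the largest dimension of a germ at $p$ of complex variety contained in $S$. We first show that a generic entire function lowers this number. The construction of $X_2$ below comes from \cite{DF2}.

\begin{lem}\label{lem:slice}
If $d(S)\geq1$, the entire functions $\ell$ with $d\big(S\cap\{\ell=\ell(p)\}\big)<d(S)$ are dense in $\mathcal{O}(\C^N)$.
\end{lem}

\begin{proof}
Write $S=\{R(Z,\overline Z)=0\}$, where $R(Z,\overline Z)$ is real and $R(Z,\overline a)$ is holomorphic in $(Z,\overline a)$ for $Z,a$ near a closed ball $\overline B$ about $p$. For $a=(a_1,\dots,a_m)\in\overline B^m$ let
\[
A_a=\{Z\in B:R(Z,\overline{a_i})=0,\ i=1,\dots,m\}.
\]
Let $C\subset S\cap B$ be an irreducible variety of dimension $d(S)$ through $p$. By polarization, $R(Z,\overline a)=0$ on $C\times C$. Set
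\[
X_1=\{a\in B:R(Z,\overline a)=0\ \ \forall Z\in C\},\qquad X_2=\{Z\in B:R(Z,\overline a)=0\ \ \forall a\in X_1\}.
\]
Then $C\subset X_2\subset X_1$, so $X_2\subset S$. Near $p$ the analytic set $X_2$ equals some $A_a$, and its dimension is at most $d(S)$. Hence $C=A_a$ near some point $x\in C$. It therefore suffices to find a dense set of $\ell$ that are not constant on any germ $(A_a,x)$ of positive dimension.

Fix $m$, and let $J$ be the space of polynomials of degree at most $k=(m+1)N+1$ without constant term. Let $E\subset B\times J$ be the set of $(x,P)$ such that, for some $a\in\overline B^m$, the point $x$ is a nonisolated point of $A_a$ and $P(Z-x)=O(|Z-x|^{k+1})$ on $A_a$. For fixed $(a,x)$ these $P$ form a complex linear subspace of codimension at least $k$. Indeed, let $y$ be a linear form that does not vanish on some limit of secant directions of $A_a$ at $x$. Then no nontrivial combination of $y,\dots,y^k$ belongs to the subspace. All these sets are globally subanalytic, so counting dimensions (see \cite{vdDM}) gives
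\[
\dim_{\mathbb{R}}E\leq2mN+2N+\dim_{\mathbb{R}}J-2k<\dim_{\mathbb{R}}J.
\]

Let $j_x\ell\in J$ be the Taylor polynomial of $\ell-\ell(x)$ at $x$. Given $\ell$, the equation $j_x(\ell+Q)=P$ determines $Q\in J$ as a smooth function of $(x,P)$. So for almost every $Q$ the graph of $x\mapsto j_x(\ell+Q)$ misses $E$. The set $E$ is a countable union of compact sets, and missing one of them is an open condition on $\ell$. Baire's theorem, applied to all these compact sets and all $m$, finishes the proof.
\end{proof}

From now on $M$ is real-analytic, $D^+$ is pseudoconvex near $p$, and $d=d(M)\leq n-1$. By Lemma \ref{lem:slice} there is an entire map $\ell=(\ell_1,\dots,\ell_d)$, vanishing at $p$, such that $M\cap\{\ell=0\}$ contains no complex curve through $p$ and $\partial r,\mathrm{d}\ell_1,\dots,\mathrm{d}\ell_d$ are independent at $p$. Then $M\cap\{\ell=0\}$ is, near $p$, a pseudoconvex real-analytic hypersurface of the complex manifold $\{\ell=0\}$. By Lemma \ref{lem:finite} it contains no local maximum set through $p$.

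Fix a small $\rho$. For an open neighborhood $U$ of $p$ let
\[
L_U=\big(\overline{D^+}\cap\overline{B_\rho}\cap\{\ell=0\}\big)\setminus U.
\]
Since $\widehat{L_U}\subset\{\ell=0\}$, Lemma \ref{lem:psc}(3) shows that $p\notin\widehat{L_U}$. Take a polynomial $P$ with $P(p)=1$ and $|P|\leq1/2$ on $L_U$. Then $h=4(P-1)$ satisfies
\begin{equation}\label{eq:phase}
h(p)=0,\qquad\Re h\leq-2\quad\text{on }L_U.
\end{equation}
This function will play the role of the FBI phase.

The next lemma sums the exponentially small errors produced by a cutoff. Let $(V_t)_{t>0}$ be an increasing family of open subsets of a hypersurface. We say that it has property $(E_m)$, $m\geq0$, if for all $t'<t$:
\begin{itemize}
\item[(a)] every smooth closed $q$-form on $V_t$, $1\leq q\leq m$, has a smooth primitive on $V_{t'}$;
\item[(b)] every sequence of exact $(m+1)$-forms tending to $0$ in $\mathcal{C}^\infty(V_t)$ has primitives tending to $0$ in $\mathcal{C}^\infty(V_{t'})$.
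\end{itemize}

\begin{lem}\label{lem:telescope}
Suppose that $(V_t)$ has property $(E_m)$, $m\geq1$, and let $\mu$ be an entire function. Then $W_t=V_t\cap\{|\mu|<t\}$ has property $(E_{m-1})$. If $\mu$ has no zeros, $(W_t)$ also satisfies \textup{(a)} for $q=m$.
\end{lem}

\begin{proof}
Take $t'<t_2<t_1<t$, and a smooth function $\chi$ of $|\mu|$, equal to $1$ for $|\mu|\leq t_1$ and supported in $|\mu|<t$. Let $f$ be a closed $q$-form on $W_t$, $1\leq q\leq m$. The forms
\[
g_\lambda=\mu^{-\lambda}\,\dbb\chi\wedge f,\qquad\lambda=0,1,\dots,
\]
are smooth and closed on $V_t$, and $t_2^\lambda g_\lambda\to0$ in $\mathcal{C}^\infty(V_t)$. They have primitives $v_\lambda$ on $V_{t_1}$, with $t_2^\lambda v_\lambda\to0$, in each of the following cases:
\begin{itemize}
\item $q<m$, by (a) and the open mapping theorem;
\item $q=m$ and $f=\dbb u$, by (b), since $g_\lambda=-\dbb(\mu^{-\lambda}\dbb\chi\wedge u)$;
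\item $q=m$ and $\mu$ has no zeros, by (b), since $g_\lambda=\dbb(\mu^{-\lambda}\chi f)$.
\end{itemize}
The $q$-forms $\chi f-v_0$ and $v_\lambda-\mu v_{\lambda+1}$ are closed on $V_{t_1}$. By (a) they have primitives $y$ and $y_\lambda$ on $V_{t'}$, with $t_2^\lambda y_\lambda\to0$. The series $y+\sum_\lambda\mu^\lambda y_\lambda$ converges in $\mathcal{C}^\infty(W_{t'})$, and there
\[
\dbb\Big(y+\sum_{\lambda}\mu^\lambda y_\lambda\Big)=\chi f-\lim_{\lambda\to\infty}\mu^\lambda v_\lambda=f.
\]
This proves the assertions about (a). Finally, let $f_j\to0$ be exact $m$-forms on $W_t$. The corresponding forms $t_2^\lambda g_{\lambda,j}$ tend to $0$ as $\lambda+j\to\infty$. Treating them as a single sequence, we can arrange the same for $t_2^\lambda v_{\lambda,j}$ and $t_2^\lambda y_{\lambda,j}$, and make the primitives of $\chi f_j-v_{0,j}$ tend to $0$. The resulting primitives of $f_j$ tend to $0$ on $W_{t'}$.
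\end{proof}

\begin{thm}\label{thm:degree}
Let $M\subset\C^{n+1}$ be a real-analytic hypersurface, pseudoconvex near $p$. Let $d$ be the largest dimension of a germ of complex variety in $M$ through $p$, and assume that $d\leq n-1$. Then the Poincar\'e lemma holds at $p$ in the degrees $1\leq q<n-d$, and it fails at $p$ in degree $n-d$. In particular it holds in degree one if and only if $d\leq n-2$.
\end{thm}

\begin{proof}
We first prove solvability, assuming $d\leq n-2$. There is a smoothly bounded pseudoconvex domain contained in $D^+\cap B_\rho$ whose boundary $\Sigma$ coincides with $M$ near $p$ (see \cite{Am}). On $\Sigma$ the smooth $\dbb$ complex is exact in the degrees $1,\dots,n-1$ and has closed range in degree $n$ \cite[Section 9.3]{CS}. So the constant family $\Sigma$ has property $(E_{n-1})$. By Lemma \ref{lem:telescope}, applied $d$ times, the family
\[
V_t=\{Z\in\Sigma:|\ell_j(Z)|<t,\ j=1,\dots,d\}
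\]
has property $(E_{n-1-d})$. Given a small neighborhood $U$ of $p$, take $h$ as in \eqref{eq:phase}, and $t$ so small that $\Re h\leq-1$ on $V_t\setminus U$. Apply the last assertion of Lemma \ref{lem:telescope} with $\mu=te^{-h-1}$. Since $W_t\subset U$ and $p\in W_{t/2}$, we obtain the Poincar\'e lemma at $p$ in the degrees $1,\dots,n-1-d$.

We now turn to degree $n-d$. Take local holomorphic coordinates $(Z',Z'')$ centered at $p$ with $Z'=\ell$, and a constant vector $\xi=(0,\xi'')$ transversal to $M$ and pointing into $D^+$. Let $C\subset M$ be a variety of pure dimension $d$ through $p$. The point $p$ is isolated in $C\cap\{Z'=0\}$. So there is a small polydisc $P=P'\times P''\subset B_\rho$ in which $C$ is a finite branched covering of $P'$, with $C\subset P'\times\frac12P''$ and $C\cap\{Z'=0\}=\{0\}$. For small $\epsilon>0$ the variety $C_\epsilon=C+\epsilon\xi$ is closed in $P$ and lies in $D^+$.

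Solve
\[
\db\omega=[C_\epsilon]\wedge\mathrm{d}Z'\qquad\text{in }P,
\]
where $\mathrm{d}Z'=\mathrm{d}\ell_1\wedge\dots\wedge\mathrm{d}\ell_d$ and $\omega$ is a current of bidegree $(N,n-d)$. Outside $C_\epsilon$ the current $\omega$ is the sum of a smooth form and an exact current. Cutting off the primitive of the latter, we can take $\omega$ smooth near $M\cap P$. Identifying $(N,q)$-forms with $(0,q)$-forms, we get a smooth closed $(n-d)$-form on the fixed neighborhood $M\cap P$. We show that, for any neighborhood $V'$ of $p$ in $M$, it is not exact on $V'$ when $\epsilon$ is small.

Let $\chi\in\mathcal{C}^\infty_c(P)$ be equal to $1$ on a neighborhood $U$ of $p$, with $M\cap\supp\chi\subset V'$, and take $h$ as in \eqref{eq:phase}. Let $\theta(Z')\geq0$ be a nonzero radial test function. We take its support so small that
\[
\Re h<-1\quad\text{on }\overline{D^+}\cap\supp\mathrm{d}\chi\cap\supp\theta,
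\]
and that $C\cap\supp\theta\subset U$. Fix $\epsilon$ such that $C_\epsilon\cap\supp\theta\subset U$ and $\Re h(\epsilon\xi)>-1/2$. The forms $\Phi_\lambda=e^{\lambda h}\theta(Z')\,\mathrm{d}\overline{Z'}$ are $\db$-closed. If $\omega=\dbb u$ on $V'$, then Stokes' theorem, first on $D^+$ and then on $M$, gives
\[
\int_{C_\epsilon}\mathrm{d}Z'\wedge\Phi_\lambda=\pm\int_Mu\wedge\db\chi\wedge\Phi_\lambda\pm\int_{D^+}\omega\wedge\db\chi\wedge\Phi_\lambda.
\]
The right-hand side is $O(e^{-\lambda})$ as $\lambda\to\infty$. The sum of $e^{\lambda h}$ over the sheets of $C_\epsilon$ is holomorphic in $Z'$. By the mean value property the left-hand side is therefore $c\,e^{\lambda h(\epsilon\xi)}$, with $c\neq0$ independent of $\lambda$. This contradicts the choice of $\epsilon$.
\end{proof}

\noindent Theorem \ref{thm:degree} says nothing about the degrees above $n-d$. For $n\geq3$ we also leave open the characterization of a single degree on a general smooth hypersurface.

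\section{Examples}

We work at the origin of $\C^3$, in degree one.

\begin{enumerate}
\item The hypersurface $\Im w=|z_1|^2e^{|z_2|^2}$ is pseudoconvex and minimal, and it is strictly pseudoconvex where $z_1\neq0$. It contains the line $z_1=w=0$, so the Poincar\'e lemma fails by Theorem \ref{thm:degree}.

\item On $\Im w=(\Re w)|z|^2$ the Levi form changes sign across the complex hypersurface $w=0$, and yet the Poincar\'e lemma holds. By Remark \ref{rmk:point} it suffices to check the two conditions at the origin.

As in the proof of Theorem \ref{thm:main}, $|\Im w|\leq\rho^2|\Re w|$ on $\widehat{K_\rho}$. The function
\[
\arctan|z|^2-\arctan(\Im w/\Re w)+\epsilon\log|w|
\]
is plurisubharmonic near $\widehat{K_\rho}\setminus\{w=0\}$, is negative on $K_\rho\setminus\{w=0\}$, and tends to $-\infty$ as $w\to0$. By Lemma \ref{lem:examples}(2), letting $\epsilon\to0$, we get $|z|^2\leq\Im w/\Re w$ on $\widehat{K_\rho}\setminus\{w=0\}$. These two inequalities give $\Hone$.

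Next let $X$ be a local maximum set, closed in $B_{2\delta}$ and disjoint from $M$, and let $a\in X\cap\widehat{K_\rho}$, $\rho<\delta$. Using the symmetry $w\mapsto-w$ we may assume $\Re w(a)>0$, and then $a\in D^+$. On $D^+$ we have $\arctan|z|^2<\arg w<3\pi/2$. So the pluriharmonic function
\[
\psi=\arg w+\Re\big(e^{-i\pi/4}w^{1/3}\big)
\]
is at least some $c_\delta>0$ on $D^+\cap\partial B_\delta$. Applying \eqref{eq:max} to $-\psi$ on $X\cap D^+$ we get $c_\delta\leq\psi(a)\leq\rho^2+\rho^{1/3}$. This is impossible for small $\rho$, which proves $\Htwo$.

\item On $\Im w=(\Re w)|z_1|^2+(\Re w)^3|z_2|^2$ the Poincar\'e lemma fails. For small $t>0$ the disc $\{z_1=0,\ |z_2|<1,\ w=t+it^2\}$ does not meet $M$. Its center is also the center of the disc $\{|z_1|^2\leq t,\ z_2=0,\ w=t+it^2\}$, whose boundary lies in $M$ and shrinks to the origin as $t\to0$. So $\Htwo$ does not hold, and Proposition \ref{prop:H2} applies.
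\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Am} E. Amar, Cohomologie complexe et applications, J. London Math. Soc. (2) 29 (1984).

\bibitem{AFN} A. Andreotti, G. Fredricks and M. Nacinovich, On the absence of Poincar\'e lemma in tangential Cauchy--Riemann complexes, Ann. Scuola Norm. Sup. Pisa (4) 8 (1981).

\bibitem{AH} A. Andreotti and C. D. Hill, E. E. Levi convexity and the Hans Lewy problem I, II, Ann. Scuola Norm. Sup. Pisa (3) 26 (1972).

\bibitem{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton University Press, 1999.

\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969).

\bibitem{BR} N. Braun Rodrigues, An FBI characterization for Gevrey vectors on hypo-analytic structures and propagation of Gevrey singularities, arXiv preprint, 2020.

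\bibitem{Br} J. Brinkschulte, The $\db$-problem with support conditions on some weakly pseudoconvex domains, Ark. Mat. 42 (2004).

\bibitem{Ca} D. Catlin, Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains, Ann. of Math. 126 (1987).

\bibitem{ChT} S. Chanillo and F. Treves, Local exactness in a class of differential complexes, J. Amer. Math. Soc. 10 (1997).

\bibitem{CS} S.-C. Chen and M.-C. Shaw, \emph{Partial Differential Equations in Several Complex Variables}, AMS/IP, 2001.

\bibitem{CT} P. D. Cordaro and F. Treves, Homology and cohomology in hypo-analytic structures of the hypersurface type, J. Geom. Anal. 1 (1991).

\bibitem{DA} J. P. D'Angelo, \emph{Several Complex Variables and the Geometry of Real Hypersurfaces}, CRC Press, 1993.

\bibitem{DF1} K. Diederich and J. E. Forn\ae ss, Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions, Invent. Math. 39 (1977).

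\bibitem{DF2} K. Diederich and J. E. Forn\ae ss, Pseudoconvex domains with real-analytic boundary, Ann. of Math. 107 (1978).

\bibitem{vdDM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).

\bibitem{Du} A. Dufresnoy, Sur l'op\'erateur $d''$ et les fonctions diff\'erentiables au sens de Whitney, Ann. Inst. Fourier 29 (1979).

\bibitem{DS} J. Duval and N. Sibony, Polynomial convexity, rational convexity, and currents, Duke Math. J. 79 (1995).

\bibitem{HT} N. Hanges and F. Treves, Propagation of holomorphic extendability of CR functions, Math. Ann. 263 (1983).

\bibitem{He} G. M. Henkin, The Lewy equation and analysis on pseudoconvex manifolds, Russian Math. Surveys 32 (1977).

\bibitem{HN} C. D. Hill and M. Nacinovich, On the failure of the Poincar\'e lemma for $\db_M$ II, Math. Ann. 335 (2006).

\bibitem{KKK} M. Kashiwara, T. Kawai and T. Kimura, \emph{Foundations of Algebraic Analysis}, Princeton University Press, 1986.

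\bibitem{La} H. B. Laufer, On sheaf cohomology and envelopes of holomorphy, Ann. of Math. 84 (1966).

\bibitem{MS} J. Michel and M.-C. Shaw, $C^\infty$-regularity of solutions of the tangential CR-equations on weakly pseudoconvex manifolds, Math. Ann. 311 (1998).

\bibitem{Sh} M.-C. Shaw, Local existence theorems with estimates for $\dbb$ on weakly pseudo-convex CR manifolds, Math. Ann. 294 (1992).

\bibitem{Si} N. Sibony, Une classe de domaines pseudoconvexes, Duke Math. J. 55 (1987).

\bibitem{Sl} Z. S\l odkowski, Local maximum property and $q$-plurisubharmonic functions in uniform algebras, J. Math. Anal. Appl. 115 (1986).

\bibitem{St} E. L. Stout, \emph{Polynomial Convexity}, Birkh\"auser, 2007.

\bibitem{T83} F. Treves, On the local solvability and the local integrability of systems of vector fields, Acta Math. 151 (1983).

\bibitem{Tbook} F. Treves, \emph{Hypo-Analytic Structures: Local Theory}, Princeton University Press, 1992.

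\bibitem{Tu} A. Tumanov, Connections and propagation of analyticity for CR functions, Duke Math. J. 73 (1994).

\end{thebibliography}

\end{document}
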